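\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\M}{\mathbb M}
\newcommand{\tM}{\widetilde{\mathbb M}}
\newcommand{\DD}{\mathbb D}
\newcommand{\I}{\mathcal I}
\newcommand{\St}{\mathcal S}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\U}{\mathcal U}
\newcommand{\cc}{\mathbf c}

\title[Density of Stable Principal Configurations]{Smooth Density of Stable
Principal Configurations and of the Simplest Umbilic Bifurcations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small {\sc Abstract.-}
For $4\le r\le\infty$, the immersions of a closed oriented surface into
$\mathbb R^3$ which satisfy the Guti\'errez--Sotomayor conditions on lines of
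curvature are shown to be dense in the $C^r$ topology, and to be exactly the
structurally stable ones. The two codimension one strata of umbilic
bifurcations are shown to be $C^r$ dense in the corresponding parts of the
bifurcation set. These density statements were known in the $C^2$ topology.}

\section{Introduction}

Throughout, $\M$ is a smooth, closed, connected and oriented surface, and
\emph{smooth} means $C^\infty$. Write $\I^r$ for the set of $C^r$ immersions
of $\M$ into $\mathbb R^3$, and $\I^{r,s}$ for this set with the $C^s$
topology, $s\le r\le\infty$.

An immersion $\alpha$ has a positive unit normal $N$ and principal curvatures
$k_1\le k_2$. Its principal directions are given by Rodrigues' equation
$dN=-k_i\,d\alpha$. Outside the \emph{umbilic set} $\U_\alpha=\{k_1=k_2\}$
they integrate to the \emph{principal foliations} $\F_1,\F_2$, whose closed
leaves are the \emph{principal cycles}. Two immersions are \emph{equivalent}
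if a homeomorphism of $\M$ matches their umbilic sets and their respective
principal foliations. An immersion is \emph{$C^s$-structurally stable} if it is
equivalent to all the immersions in one of its neighborhoods in $\I^{r,s}$.

Darboux described the principal foliations near a generic umbilic point. The
global theory is due to Guti\'errez and Sotomayor \cite{GS1,GS2,GS3}, who
introduced the class $\St^r\subset\I^r$, $r\ge4$, defined by four conditions:
\begin{itemize}
\item[a)] each umbilic point is Darbouxian (see Section \ref{s4});
\item[b)] each principal cycle is \emph{hyperbolic}, that is, its return map
has derivative different from $1$;
\item[c)] no leaf is a \emph{connection}, that is, an umbilic separatrix at
both of its ends;
\item[d)] the limit set of each half leaf is an umbilic point or a principal
cycle.
\end{itemize}
(The usual form of d) also allows connections in limit sets. Under c) this
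makes no difference.) They proved that $\St^r$ is $C^3$ open, consists of
$C^3$-structurally stable immersions, and is $C^2$ dense.

Guti\'errez, Sotomayor and Garcia \cite{GSG} studied the two simplest
violations of a), the umbilics $D^1_2$ and $D^1_{2,3}$. Their main global
results, Theorems 3 and 4 of \cite{GSG}, concern the immersions which have one
such point and otherwise satisfy a)--d). These form codimension one
submanifolds, which are $C^2$ dense in the corresponding classes of
non-Darbouxian immersions. Umbilics of codimension two were classified
afterwards in \cite{GaS2}.

The $C^2$ topology does not control the type of an umbilic or the derivative of
a return map. Raising the density class of $\St^r$ from $2$ to $3$ is Problem 1
in the survey \cite{SG}, where it is related to the Closing Lemma. I know of no
earlier solution. For general positive quadratic differential forms, whose
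coefficients can be perturbed freely, a density theorem was proved by
Gu\'{\i}\~nez \cite{Gu}.

This paper proves all these density statements for immersions in the $C^r$
topology, for every $r$ up to $\infty$ (Theorem \ref{t:dense}). It also proves
that a)--d) are necessary for structural stability (Theorem \ref{t:char}).
Thus Peixoto's theorem for flows on orientable surfaces \cite{Pe} holds in full
for principal configurations. The approximation can be made without changing
the immersion near its umbilics, which may have any codimension provided they
have finitely many sectors (Theorem \ref{t:rel}).

The new ingredient is local, and is given in Section \ref{s2}. A principal line
field cannot be rotated at will by deforming the surface. However, wherever a
certain fifth order invariant is not zero, the \emph{holonomy} across a small
box can be pushed to one side by a smooth deformation supported in the box.
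Section \ref{s3} uses these deformations to obtain b), c) and d). Its scheme,
which is to create connections and then break them, is Peixoto's; see \cite{Pe}
and \cite[Chapter 4]{PM}. Full proofs are given, since the foliations need not
be orientable and only special perturbations are available. The main theorems
are stated and proved in Section \ref{s4}.

\section{Principal Foliations and their Local Deformations}\label{s2}

In Sections \ref{s2} and \ref{s3} all immersions are smooth, and leaves are
those of $\F_1$. The sign of $\Delta=k_2-k_1$ is never used, so everything
applies to $\F_2$ as well.

\subsection{Preliminaries on principal charts}

Near a non-umbilic point take a positive chart $(u,v)$ in which the leaves of
$\F_1$ are the lines $v=\mathrm{const}$ and the fundamental forms are
$$I=E\,du^2+G\,dv^2,\qquad II=k_1E\,du^2+k_2G\,dv^2 .$$
Then $\alpha_{uv}=\Gamma_1\alpha_u+\Gamma_2\alpha_v$, where, by the Codazzi
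equations,
\begin{equation}\label{e:cod}
\Gamma_1=\frac{E_v}{2E}=\frac{k_{1,v}}{\Delta},\qquad
\Gamma_2=\frac{G_u}{2G}=-\frac{k_{2,u}}{\Delta}.
\end{equation}
Put
$$\kappa=\sqrt{\frac EG}\;\frac{k_{1,u}}{\Delta},\qquad
\Theta=\frac{(\log|\kappa|)_{uv}}{\sqrt{EG}}\quad\text{where }\kappa\ne0 .$$
Up to sign, $\kappa$ is one of Blaschke's coefficients in Lie sphere geometry;
see \cite{Fe}. A change of principal chart multiplies it by a function of $u$
and a function of $v$. So the following notion does not depend on the chart.

\begin{definition}
A \emph{twist point} is a non-umbilic point at which $\kappa\ne0$ and
$\Theta\neq0$. A \emph{twist box} is a rectangle
$Q=[-\ell,\ell]\times[-2\delta,2\delta]$, in a positive principal chart, which
consists of twist points.
\end{definition}

Being a twist point is an open condition on the pair formed by the immersion
and the point.

\subsection{The twist deformation}

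\begin{proposition}\label{p:twist}
Let $Q$ be a twist box of $\alpha$, and let $\xi(v)$ be a smooth function
supported in $[-\delta,\delta]$. There is a smooth function $\phi$, supported
in $(-\ell,\ell)\times[-\delta,\delta]$, with the following properties. Let
$H_t$ be the transition map from $u=-\ell$ to $u=\ell$ along the leaves of
$\alpha_t=\alpha+t\phi N$. Then:
\begin{itemize}
\item[i)] $\partial_tH_t|_{t=0}=\xi$;
\item[ii)] if $\xi=\chi^5$ with $\chi\ge0$ smooth, there is $t_0>0$ such that
$\partial_tH_t(v)\ge\frac12\xi(v)$ for all $v$ and all $|t|\le t_0$.
\end{itemize}
\end{proposition}

\begin{proof}
For any $\phi$ with such a support, the normal of $\alpha_t$ is
$$N-t(\phi_u\alpha_u/E+\phi_v\alpha_v/G)+O(t^2).$$
Hence the mixed coefficients of the two fundamental forms of $\alpha_t$ are
$$F=O(t^2),\qquad f=t(\phi_{uv}-\Gamma_1\phi_u-\Gamma_2\phi_v)+O(t^2).$$
In the usual notation, the slope $p=dv/du$ of a principal direction satisfies
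$(Fg-Gf)p^2+(Eg-Ge)p+Ef-Fe=0$. So the slope of the deformed foliation is
$$p(u,v,t)=t\,w\,(\phi_{uv}-\Gamma_1\phi_u-\Gamma_2\phi_v)+O(t^2),
\qquad w=-\frac1{G\Delta}.$$
Integration by parts in $u$ gives
$$\partial_tH_t|_{t=0}=\int(A\phi_v+B\phi)\,du,\qquad
A=-(w_u+\Gamma_2w),\quad B=(\Gamma_1w)_u .$$
Let $W=1/(G\Delta^2)$. By \eqref{e:cod}, $W_u=2Wk_{1,u}/\Delta$, and therefore
$$A=Wk_{1,u}\neq0,\qquad B=-(Wk_{1,v})_u=-A\,(\log|Ek_{1,u}|)_v .$$
Since $Ek_{1,u}A=\kappa^2$, it follows that $B-A_v=-A(\log\kappa^2)_v$. Thus
$$\partial_tH_t|_{t=0}=\frac{d}{dv}\int A\phi\,du
-\int A\phi\,(\log\kappa^2)_v\,du .$$
For $\phi=\psi_u/A$, with $\psi$ of compact support, this becomes
\begin{equation}\label{e:var}
\partial_tH_t|_{t=0}=\int\psi\,(\log\kappa^2)_{uv}\,du .
\end{equation}
Fix a smooth $\zeta(u)\ge0$, not identically zero, supported in $(-\ell,\ell)$.
The function $m(v)=\int\zeta\,(\log\kappa^2)_{uv}\,du$ has no zeros, because
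$\Theta$ has constant sign on $Q$. The choice $\psi=\zeta(u)\xi(v)/m(v)$
proves i).

For ii), the terms of higher order must be controlled where $\xi$ is small.
The function $\phi$ is $\chi(v)^5$ times a smooth function. So its $2$-jet
$J$ satisfies $J=O(\chi^3)$ and $J_v=O(\chi^2)$. Moreover $p=P(u,v,tJ)$, with
$P$ smooth and $P(u,v,0)=0$. Therefore, uniformly for small $t$,
$$p_t=O(\chi^3),\quad p_{tv}=O(\chi^2),\quad p_{tt}=O(\chi^6),\quad
p=O(t\chi^3),\quad p_v=O(t\chi^2).$$
Let $V(u)$ solve $V'=p(u,V,t)$, $V(-\ell)=v$. Since
$(\chi\circ V)'=O(\chi\circ V)$, Gronwall's inequality gives
$\chi=O(\chi(v))$ on the whole range of $V$. Hence $V-v=O(t\chi(v)^3)$, and
$$p_t(u,V,t)=p_t(u,v,0)+O(t\chi(v)^5).$$
The variational equation now yields
$$\partial_tH_t(v)=\int_{-\ell}^{\ell}
\exp\Big(\int_u^\ell p_v(s,V(s),t)\,ds\Big)\,p_t(u,V(u),t)\,du
=\xi(v)+O(t\chi(v)^5).$$
The last expression is $(1+O(t))\,\xi(v)$, which proves ii).
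\end{proof}

Part i) is in the spirit of Gromov's observation that generic underdetermined
linear operators have differential right inverses \cite[2.3.8]{Gr}.

\subsection{Abundance of twist points}

\begin{proposition}\label{p:jets}
In the space of $7$-jets of immersions at non-umbilic points there are
submanifolds $Z_1,Z_2$ of codimension $3$ such that every arc of leaf along
which the $7$-jet avoids $Z_1\cup Z_2$ contains a twist point.
\end{proposition}

\begin{proof}
Let $e_1=\partial_u/\sqrt E$ and $e_2=\partial_v/\sqrt G$, and set
$$Z_1=\{e_1k_1=e_1^2k_1=e_1^3k_1=0\},\qquad
Z_2=\{e_1k_1\ne0,\ \Theta=e_1\Theta=e_1^2\Theta=0\}.$$
An arc which avoids $Z_1$ has a subarc on which $\kappa\ne0$. If it also avoids
$Z_2$, then $\Theta$ does not vanish identically on that subarc. It remains to
find the codimensions.

By \eqref{e:cod}, the functions $g_1=e_2\log\sqrt E$ and $g_2=e_1\log\sqrt G$
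depend only on the $3$-jet of the immersion. For every function $\varphi$,
$$\varphi_{uv}/\sqrt{EG}=e_1e_2\varphi+g_2\,e_2\varphi
=e_2e_1\varphi+g_1\,e_1\varphi .$$
Apply this to the terms of
$\log|\kappa|=\log|e_1k_1|+\log E-\log\sqrt G-\log|\Delta|$, and differentiate
along $e_1$. The result is
$$e_1^j\Theta=\frac{e_1^{j+1}e_2e_1k_1}{e_1k_1}
+(\text{a function of the $(4+j)$-jet}),\qquad j=0,1,2.$$

Write the surface as a graph over its tangent plane, with the axes $x,y$ along
$e_1,e_2$. Add to the height a homogeneous polynomial $\eta$ of degree $n\ge3$.
This leaves the $(n-1)$-jet unchanged. It changes $k_1$ by $\eta_{xx}$ plus
terms of order at least $n-1$, and it changes $e_1,e_2$ by terms of order at
least $n-2$. At the origin, therefore, $\eta=\epsilon x^{j+2}$ changes
$e_1^jk_1$ by $(j+2)!\,\epsilon$, and $\eta=\epsilon x^{4+j}y$ changes
$e_1^j\Theta$ by $(4+j)!\,\epsilon/e_1k_1$. In these directions both systems of
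three equations have invertible triangular Jacobian matrices.
\end{proof}

\section{Global Effects of Twist Deformations}\label{s3}

\subsection{Umbilic points of finite type}

\begin{definition}
An isolated umbilic $q$ is of \emph{finite type} if, for each principal
foliation, some neighborhood of $q$ is a finite union of hyperbolic, parabolic
and elliptic sectors. The half leaves which bound the hyperbolic sectors are
the \emph{separatrices}. Any other half leaf which tends to $q$ is said to be
\emph{absorbed}.
\end{definition}

Half leaves which agree near $q$ are identified, so there are finitely many
separatrices. Only the following properties of sectors will be used. Here $V$
is an arbitrary neighborhood of $q$.
\begin{itemize}
\item[(F1)] A half leaf which stays close enough to $q$ tends to $q$.
\item[(F2)] An absorbed half leaf has a point such that all the equally
directed half leaves starting near that point stay in $V$ and are absorbed.
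\item[(F3)] Each side of a separatrix is \emph{hyperbolic} or \emph{absorbing}.
On a hyperbolic side, nearby leaves cross the sector and leave along its other
boundary, which may be the same separatrix. On an absorbing side, nearby leaves
follow the separatrix into $V$, stay there and are absorbed.
\end{itemize}

For the rest of this section fix a smooth immersion $\alpha$ whose umbilics are
all of finite type. The set $\U=\U_\alpha$ is finite, and possibly empty. Let
$\DD$ be a union of disjoint closed discs around its points. Take the discs so
small that, for both foliations, (F1) applies in $\DD$ and no leaf containing a
separatrix lies entirely in $\DD$. Define
$$\X=\{\beta\in\I^\infty:\ \beta=\alpha\text{ on }\DD,\ \ \U_\beta=\U\}.$$
With the $C^\infty$ topology, $\X$ is an open subset of a closed affine
subspace of $C^\infty(\M,\mathbb R^3)$. So it is a second countable Baire
space. The germs of the separatrices are the same for all $\beta\in\X$.

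Let $\X_0$ be the set of $\beta\in\X$ for which \emph{every leaf either
contains a twist point outside $\DD$ or is absorbed at both ends}.

\begin{proposition}\label{p:X0}
The set $\X_0$ is open and dense in $\X$.
\end{proposition}

\begin{proof}
Leaves contained in $\DD$ are absorbed at both ends, by the choice of $\DD$.
For the leaf of $\beta$ through a point $x$ of the compact set
$\M\setminus\operatorname{int}\DD$, each of the two alternatives is an open
condition on $(\beta,x)$; for the second one use (F2) with $V\subset\DD$. So
$\X_0$ is open. By Thom's Transversality Theorem, applied on compact subsets of
$\M\setminus\DD$, the $7$-jet of a generic $\beta\in\X$ avoids $Z_1\cup Z_2$ on
$\M\setminus\DD$. Such a $\beta$ is in $\X_0$, by Proposition \ref{p:jets}.
\end{proof}

\subsection{Oriented leaves and return maps}\label{ss:or}

For $\beta\in\X$, let $\tM$ be the double covering of $\M\setminus\U$ formed by
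the orientations of $\F_1$. The foliation lifts to a flow without equilibria,
which is slowed down near $\U$ so as to be complete. The covering involution
$\iota$ reverses the direction of the flow. The coverings of nearby immersions
are identified in the natural way. A half orbit without limit points in $\tM$
tends to an umbilic.

Each separatrix gives two orbits, an \emph{outgoing} and an \emph{incoming}
separatrix. Connections lift to the orbits which are both. They are finite in
number, and their union is closed in $\tM$.

The surface $\tM$ inherits the orientation of $\M$, so each orbit has a left
and a right side. Transversals are given a coordinate $y$ which increases to
the left. All holonomy maps are then increasing.

To \emph{twist} $\beta$ in a twist box $Q$ disjoint from $\DD$ will mean to form
the family $\beta_t\in\X$ of Proposition \ref{p:twist} ii), with $\chi=1$ on
$[-\delta/2,\delta/2]$. The box has two lifts. In $Q^+$ the flow runs towards
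increasing $u$, and $y=v$. In $Q^-$ it runs the other way, and $y=-v$. The
transition maps are $H_t^+=H_t$ and $H^-_t(y)=-H_t^{-1}(-y)$. For small $|t|$,
therefore,
\begin{equation}\label{e:mono}
\partial_tH_t^\pm\ge0,\qquad\text{and}\qquad
\partial_tH_t^+(y)\ge\tfrac12\quad\text{if }|H_t^+(y)|\le\delta/4 .
\end{equation}
Thus, for $t>0$, orbits are pushed to their left \emph{in whichever direction
they cross the box}. This is why non-orientability of the foliation causes no
difficulty. Replacing $(u,v)$ by $(-u,-v)$, either lift can be taken as $Q^+$.

A box centered on a cycle or on a connection is always taken so small that it
meets that leaf only along $v=0$, and meets no other connection.

\begin{proposition}\label{p:dom}
Let $\Sigma\subset\tM$ be a compact one-dimensional submanifold transversal to
the flow. Suppose that $x\in\Sigma\setminus\partial\Sigma$ does not return to
$\Sigma$ and is not on an incoming separatrix. Then no point of $\Sigma$ near
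$x$ returns to $\Sigma$.
\end{proposition}

\begin{proof}
Let $\Sigma_0$ consist of $\partial\Sigma$, the points whose first return is in
$\partial\Sigma$, and the non-returning points on incoming separatrices. This
set is finite and does not contain $x$. The returning points form an open
subset of $\Sigma\setminus\Sigma_0$, on which the first return time is
continuous. If the statement fails, there is thus an arc
$[x_0,x_1]\subset\Sigma\setminus\Sigma_0$ all of whose points return, except
$x_0$. By (F2), the forward orbit $\gamma$ of $x_0$ is not absorbed. So it has
a limit point $z\in\tM$.

Let $S$ be the union of the open first return arcs of the points of
$(x_0,x_1)$. It is an open set disjoint from $\gamma$. Let $\lambda$ be the
closed first return arc of $x_1$. Take a short transversal $\tau$ through $z$
which meets $\Sigma\cup\lambda$ at most at $z$. Since $\gamma$ is not closed,
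it crosses $\tau$ at three points $z_1<z_2<z_3$ on the same side of $z$.

The points of $\tau$ just to one side of $z_2$ belong to $S$. They lie in a
component of $S\cap\tau$ with endpoints $z_2$ and $z'\in[z_1,z_3]$. The
projection of this component to $(x_0,x_1)$ along the orbits is strictly
monotone, and tends to $x_0$ at $z_2$. Near $z'$ its values therefore lie in a
compact subarc of $(x_0,x_1]$. The closed first return arcs of that subarc form
a compact set, which must contain $z'$. As $z'\notin S$, it follows that
$z'\in\Sigma\cup\lambda$. This contradicts the choice of $\tau$.
\end{proof}

\subsection{Creation of umbilic connections}

\begin{proposition}\label{p:con}
Let $\U\ne\emptyset$ and $\beta\in\X_0$. Suppose that an orbit $\gamma$ has an
$\omega$-limit point $p\in\tM$ whose orbit is neither closed nor a connection.
Then every neighborhood of $\beta$ in $\X_0$ contains an immersion with more
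connections than $\beta$.
\end{proposition}

\begin{proof}
\emph{Step 1: a closed transversal.} Neither half of the orbit of $p$ is
absorbed. Indeed, $\gamma$ passes near each point of that orbit at arbitrarily
late times, so (F2) would confine a forward half of $\gamma$ to a small
neighborhood of an umbilic, away from $p$. Since $\beta\in\X_0$, the point $p$
can be moved along its orbit so that it lies over a twist point outside $\DD$.

As the orbit of $p$ is not a connection, one of its halves has a limit point in
$\tM$. So it crosses some short transversal at two distinct points. The
standard construction on an oriented surface, which tilts the arc between two
consecutive crossings, gives a simple closed transversal $C\subset\tM$ meeting
this orbit. Move $C$ by the flow so that $p\in C$.

\emph{Step 2: both kinds of separatrices meet $C$ arbitrarily near $p$.}
Let $\pi$ be the first return map of $C$. Its domain is open, and it is not
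empty because $\gamma$ crosses $C$ infinitely often. The domain is not all of
$C$. Otherwise $\pi$ would be a homeomorphism of the circle, and the orbits
through $C$ would fill a compact component of $\tM$. But each component covers
the non-compact surface $\M\setminus\U$.

By Proposition \ref{p:dom}, the boundary points of the domain lie on incoming
separatrices. So the closure $\Lambda$ of the set of points of $C$ on incoming
separatrices is not empty. Moreover, each component of $C\setminus\Lambda$
which meets the domain is contained in it, and is mapped by $\pi$ into a
component.

Suppose that $p$ belongs to a component $K$. Let $x_0,x_1,\dots$ be successive
visits of $\gamma$ to $K$, with $x_1=\pi^k(x_0)$. Then $\pi^k$ is an increasing
map of $K$ into itself, and $\pi^j(K)\cap K=\emptyset$ for $0<j<k$. Hence
$x_{n+1}=\pi^k(x_n)$ for all $n$. The sequence $x_n$ is monotone, so it
converges to $p$, and $\pi^k(p)=p$. This is excluded, so $p\in\Lambda$.

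The same argument applies to $\pi^{-1}$ and the outgoing separatrices, with the
relation $x_n=\pi^{-k}(x_{n+1})$.

\emph{Step 3: twisting.} Take a twist box $Q$, disjoint from $\DD$ and from the
connections, with $Q^+$ centered at $p$. Let $\Sigma^\pm$ be the exit side of
$Q^\pm$. Choose first $\ell$ and then $\delta$ so that $\Sigma^+$ misses
$C\cup\iota C$, and so that an arc of $C$ crosses $Q^+$ from bottom to top.
Twist in $Q$. Fix $t_0>0$ such that, for $|t|\le t_0$, the immersion $\beta_t$
is in the given neighborhood, \eqref{e:mono} holds, and $C$ and $\iota C$ remain
transversal. The connections of $\beta$ persist. Assume, for a contradiction,
that no $\beta_t$ with $|t|\le t_0$ has a connection which meets $Q$.

Let $0<\eta<\min(\delta,t_0)/4$. By Step 2 there are points
$y_1,y_2\in(-\eta,\eta)\subset\Sigma^+$, with $y_1$ on an outgoing separatrix
$\sigma$ and $y_2$ on an incoming separatrix $\sigma'$. They are distinct.
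Suppose that $y_1<y_2$; in the other case use negative $t$.

Continue these transversal crossings to crossings $y_1(t),y_2(t)$ of $\Sigma^+$
by the separatrices $\sigma_t,\sigma'_t$ of $\beta_t$. Let $[0,t^*)$ be the
largest subinterval of $[0,t_0)$ on which both continuations exist. Locally in
$t$, the point $y_1(t)$ is the image of a fixed point under a composition of
fixed holonomies and maps $H_t^\pm$, the last of which is $H_t^+$. The point
$y_2(t)$ is obtained similarly from inverses of such maps. By \eqref{e:mono},
$y_1'\ge0\ge y_2'$. The two points never coincide, so both stay in
$[y_1,y_2]$. Then \eqref{e:mono} gives $y_1'\ge\frac12$, and hence
$t^*\le4\eta<t_0$.

\emph{Step 4: both continuations extend beyond $t^*$.} This will be the
contradiction. For $t<t^*$ consider the arc of $\sigma_t$ from a fixed point
near its umbilic to $y_1(t)$. Its ends avoid the closed transversals $C$ and
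$\iota C$, so the number of its crossings with each is constant. Every passage
through $Q^+$ or $Q^-$ produces such a crossing. So the arc meets
$\Sigma=\Sigma^+\cup\Sigma^-$ at most $n$ times, with $n$ independent of $t$.

Shorten $\Sigma^\pm$ to $|y|\le\delta'$, where $\delta'\in(\delta,2\delta)$ is
chosen so that $\sigma_{t^*}$ misses $\partial\Sigma$. An orbit is not affected
by the twist until it enters the part $|y|\le\delta'$ of $Q^\pm$, and it leaves
this part through $\Sigma$. So $\sigma_{t^*}$ meets $\Sigma$, and the set of
points of $\Sigma$ which return to $\Sigma$ does not depend on $t$.

If $\sigma_{t^*}$ meets $\Sigma$ at least $n$ times, its first $n$ crossings
continue to the first $n$ crossings of $\sigma_t$, for $t$ near $t^*$.
Otherwise it has a last crossing. Since $\sigma_{t^*}$ is not a connection,
Proposition \ref{p:dom} shows that the points near this crossing do not return.
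Then, for $t$ near $t^*$, all the crossings of $\sigma_t$ continue those of
$\sigma_{t^*}$. In both cases $y_1(t)$, for $t$ slightly less than $t^*$, is
the continuation of a crossing of $\sigma_{t^*}$. So it extends beyond $t^*$.

The same reasoning applies to the outgoing separatrix $\iota\sigma'_t$, and to
its crossing with $\Sigma^-$ which follows $\iota y_2(t)$. So $y_2(t)$ extends
too.
\end{proof}

\subsection{Limit sets and principal cycles}

\begin{proposition}\label{p:cd}
Conditions {\rm c)} and {\rm d)} hold for $\F_1$ on an open and dense subset of
$\X_0$.
\end{proposition}

\begin{proof}
Suppose first that $\U\neq\emptyset$. Call a forward orbit \emph{trapped} if it
is absorbed, or if it meets the interior of a compact transversal arc which a
return map sends into its own interior. This is an open condition on the pair
formed by the immersion and the initial point. A connection is not trapped.

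Any non-empty open subset of $\X_0$ contains an immersion at which the number
of trapped outgoing separatrices is largest. On a small neighborhood $\V$ of
it, exactly the same separatrices are trapped. Call the other outgoing
separatrices \emph{free}; they are not trapped for any element of $\V$. It is
enough to prove c) and d) on $\V$.

If the left side of a connection is hyperbolic at its final umbilic, the orbits
just to its left go on along the left side of an outgoing separatrix, called
its \emph{left successor}. A \emph{left circuit} is a cyclic sequence of
distinct connections in $\tM$, each the left successor of the preceding one.
Right successors and circuits are defined likewise. Exchanging left and right
in the arguments below amounts to changing the sign of $t$.

\emph{Step 1: no element of $\V$ has a circuit.} Suppose that $\sigma$ belongs
to a left circuit. Take a twist box with $Q^+$ centered on $\sigma$. On the
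entrance side of $Q^+$, the return map $\pi$ along the circuit is defined for
small $y>0$, and $\pi(0^+)=0$.

Suppose that $\pi(y_0)<y_0$ for some small $y_0$, and twist with small $t>0$.
The map $H_t^+$ sends $[0,y_0]$ into $y>0$, and a passage through $Q^-$, if
there is one, keeps these orbits to the left of the circuit. So the new return
map is defined on $[0,y_0]$ and sends it into $(0,y_0)$. The free separatrix
$\sigma_t$ passes through $y=0$, and so is trapped. This is impossible.

If $\pi(y_0)>y_0$, apply the same argument to the right circuit obtained by
$\iota$. If $\pi$ is the identity, first twist with $t<0$ in another box,
centered on the cycle through $y_0$ just outside $Q$ and disjoint from $Q$.
This preserves the circuit and gives $\pi(y_0)<y_0$.

\emph{Step 2: no free separatrix spirals onto a cycle.} Suppose that one does,
from the left. On the entrance side of a twist box centered on the cycle,
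$\pi(0)=0$ and $\pi(y_0)<y_0$ for some small $y_0>0$. After a twist with small
$t>0$, the arc $[0,y_0]$ is sent into its interior, which the separatrix still
meets. This is again impossible.

\emph{Step 3: if $\beta\in\V$ has the largest number of connections in $\V$,
it satisfies} d). Let $\gamma$ be a forward orbit which does not tend to an
umbilic. By Proposition \ref{p:con}, its limit points in $\tM$ lie on closed
orbits or connections. Suppose that $\gamma$ accumulates on a connection, say
from the left. That side cannot be absorbing at the final umbilic. So $\gamma$
accumulates from the left on the left successor, which must then be a
connection too. Repeating this produces a circuit, contrary to Step 1. Hence
$\gamma$ accumulates on a closed orbit, which is then its whole limit set.

\emph{Step 4: there are no free separatrices.} Take $\beta$ as in Step 3. By
Steps 2 and 3, all its free separatrices are connections. Suppose that $\sigma$
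is one of them, and follow its left successors. By Step 1 this chain ends,
either at a connection with an absorbing left side or at a trapped separatrix.
Twist with small $t>0$, with $Q^+$ centered on $\sigma$. Then $\sigma_t$ leaves
$Q^+$ slightly to the left of $\sigma$, and by \eqref{e:mono} it follows the
chain on its left. In the first case it is absorbed, by (F3). In the second it
passes, as $t\to0$, arbitrarily near a fixed point of the trapped separatrix.
Either way $\sigma_t$ is trapped, a contradiction.

Thus no element of $\V$ has a connection, and Step 3 applies to all of them.

\smallskip
Suppose now that $\U=\emptyset$. Then c) is void, and $\tM$ is a torus or a
pair of tori exchanged by $\iota$. If there is a cycle, d) follows from the
Poincar\'e--Bendixson Theorem, after cutting each torus along a closed orbit.
Hyperbolic cycles persist, so it suffices to produce one by a small
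perturbation of any $\beta\in\X_0$.

If $\beta$ has no cycle, take a closed transversal $C$ through a minimal set.
By Proposition \ref{p:dom} its return map is a diffeomorphism of $C$. By
Denjoy's Theorem it is conjugate to an irrational rotation. Twist in a box
whose lifts are disjoint from $C$. For small $t>0$, \eqref{e:mono} shows that
the lifted return maps satisfy $\pi_t\ge\pi_0$, with strict inequality on an
interval. By minimality, $\pi_t^n>\pi_0^n$ everywhere for some $n$, so $\pi_t$
has a larger rotation number than $\pi_0$. By continuity the rotation number is
rational for arbitrarily small $t$, and this gives a cycle.

Given a cycle, take a twist box on it. Apply Proposition \ref{p:twist} i) to
two functions $\xi$, equal to $1$ and to $v$ near $v=0$. In the resulting
two-parameter family, $(\pi(0),\pi'(0))$ is a local diffeomorphism of the
parameters. So $\pi(0)=0$ and $\pi'(0)\ne1$ for arbitrarily small values of
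them.
\end{proof}

\begin{proposition}\label{p:b}
Condition {\rm b)} holds for $\F_1$ on a residual subset of $\X_0$.
\end{proposition}

\begin{proof}
Let $Y_n\subset\X_0\times\M$ be the set of pairs $(\beta,x)$ such that $x$ lies
on a cycle $\cc$ of $\beta$ of length at most $n$. Fix such a pair, and a twist
$\beta+t\phi N$ in a box centered on $\cc$. For $\beta'$ in a neighborhood
$\mathcal W$ of $\beta$, the return map $\pi_{\beta'}$ is defined near a fixed
arc $[-\eta,\eta]$, and there its derivative with respect to $\beta'$ in the
fixed direction $\phi N$ is positive. By Sard's Theorem, for almost all small
$t$ the fixed points of $\pi_{\beta'+t\phi N}$ in $[-\eta,\eta]$ are all
hyperbolic. This property therefore holds on an open and dense subset of
$\mathcal W$.

If $(\beta',x')\in Y_n$ is near $(\beta,x)$, the cycle through $x'$ stays near
$\cc$. It corresponds to a periodic point of the increasing map $\pi_{\beta'}$,
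and hence to a fixed point in $[-\eta,\eta]$. So each point of $Y_n$ has a
neighborhood in which the pairs with a non-hyperbolic cycle project to a
nowhere dense subset of $\X_0$. Countably many of these neighborhoods cover all
the sets $Y_n$.
\end{proof}

\section{Density and Principal Structural Stability}\label{s4}

The following local facts are taken from \cite[Section 2]{GSG}. Near an umbilic
the surface is, in suitable orthonormal coordinates, the graph of
$$h(u,v)=\tfrac k2(u^2+v^2)+\tfrac a6u^3+\tfrac b2uv^2+\tfrac c6v^3+O(4).$$
\emph{Condition $T$} says that the derivative of $(h_{vv}-h_{uu},h_{uv})$ at
the origin is invertible, that is, $b(b-a)\ne0$. Put
$\mathcal P(p)=p(bp^2-cp+a-2b)$.
\begin{itemize}
\item The point is \emph{Darbouxian} if $T$ holds and the roots of $\mathcal P$
are simple. Each foliation then has one hyperbolic sector ($D_1$), one
hyperbolic and one parabolic sector ($D_2$), or three hyperbolic sectors
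($D_3$). The other umbilic jets have codimension at least $3$, so generically
all umbilics are Darbouxian.
\item It is of type $D^1_2$ if $T$ holds and $\mathcal P$ has a simple root and
a double root. Each foliation has one hyperbolic and one parabolic sector.
Arbitrarily small perturbations turn the point into a $D_1$, and others turn it
into a $D_2$.
\item It is of type $D^1_{2,3}$ if $a=b\ne0$ and, at the origin,
$$b(h_{uuvv}-h_{uuuu}+2k^3)-c\,h_{uuuv}\ne0 .$$
Each foliation has two hyperbolic sectors, and one of them also has a parabolic
sector.
\end{itemize}
All these points are of finite type.

Let $\I_1^r(a_1)$ be the set of immersions in $\I^r$ with a non-Darbouxian
umbilic which satisfies $T$. Let $\I_1^r(a_2)$ be the set of those with an
umbilic at which $T$ fails. Let $\St_1^r(a_1)$, respectively $\St_1^r(a_2)$,
consist of the immersions which satisfy b), c), d) and have exactly one
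non-Darbouxian umbilic, of type $D_2^1$, respectively $D^1_{2,3}$.

\begin{theorem}[Guti\'errez and Sotomayor \cite{GS1,GS3}]\label{t:GS}
For $r\ge4$, the set $\St^r$ is open in $\I^{r,3}$, and its elements are
$C^3$-structurally stable.
\end{theorem}

The three theorems that follow are the main results.

\begin{theorem}\label{t:rel}
Let $\alpha$ be a smooth immersion whose umbilics are all of finite type. Then
$\alpha$ is a $C^\infty$ limit of immersions which satisfy {\rm b), c)} and
{\rm d)}, have the same umbilic set as $\alpha$, and coincide with $\alpha$ on
a fixed neighborhood of that set.
\end{theorem}

\begin{proof}
Apply Propositions \ref{p:X0}, \ref{p:cd} and \ref{p:b} to each of the two
foliations. This gives two residual subsets of the same Baire space $\X$. Their
intersection is dense in $\X$, and $\alpha\in\X$.
\end{proof}

\begin{theorem}\label{t:dense}
Let $4\le r\le\infty$.
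\begin{itemize}
\item[i)] Every $\alpha\in\I^r$ is a $C^r$ limit of elements of $\St^\infty$.
In particular, $\St^r$ is open and dense in $\I^{r,s}$ for $3\le s\le r$.
\item[ii)] For $j=1,2$, every $\alpha\in\I^r_1(a_j)$ is a $C^r$ limit of
elements of $\St_1^\infty(a_j)$. In particular, for $r\ge5$, the set
$\St_1^r(a_j)$ is dense in $\I_1^r(a_j)$ with the $C^r$ topology.
\end{itemize}
\end{theorem}

\begin{proof}
For i), approximate $\alpha$ by a smooth immersion with only Darbouxian
umbilics, and apply Theorem \ref{t:rel}. Openness comes from Theorem
\ref{t:GS}.

For ii), let $q$ be the umbilic in the definition of $\I_1^r(a_j)$. Approximate
$\alpha$ by a smooth immersion with the same $3$-jet at $q$.

If $j=1$, the polynomial $\mathcal P$ has a multiple root. So $q$ is of type
$D_2^1$ unless the root is triple, that is, $c=0$ and $a=2b$. In that case a
small change of $c$ makes it a $D_2^1$.

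If $j=2$, rotate the coordinates so that the $u$-axis lies in the kernel of the
derivative of $(h_{vv}-h_{uu},h_{uv})$. Then $h_{uuv}(0)=0$ and $a=b$. Change
$a$ and $b$ slightly so that $a=b\ne0$, and then change $h_{uuuu}(0)$ slightly
so that $q$ is of type $D^1_{2,3}$.

In both cases $q$ is now an isolated umbilic. By transversality, a small
perturbation supported away from $q$ makes all the other umbilics Darbouxian.
Theorem \ref{t:rel} completes the proof.
\end{proof}

\begin{theorem}\label{t:char}
Let $4\le r\le\infty$ and $3\le s\le r$. An immersion $\alpha\in\I^r$ is
$C^s$-structurally stable if and only if it belongs to $\St^r$.
\end{theorem}

\begin{proof}
Sufficiency is Theorem \ref{t:GS}. For necessity, note first that an element of
$\St^r$ has finitely many cycles. Otherwise, by (F1), they would accumulate at
a non-umbilic point. Neither half of its leaf could be absorbed or have a
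hyperbolic cycle as its limit set. By d), that leaf would be a connection.

Let $\alpha$ be stable. By Theorem \ref{t:dense} i), all the immersions in a
$C^r$ neighborhood $\V$ of $\alpha$ are equivalent to one element of $\St^r$.
So their umbilics are topologically Darbouxian, with a fixed number of each
type. They also have a fixed finite number of cycles, and each cycle either
attracts on both sides or repels on both sides.

\emph{Umbilics.} If a) fails for $\alpha$, then $\V$ meets $\St_1^\infty(a_1)$
or $\St_1^\infty(a_2)$, by Theorem \ref{t:dense} ii). In the first case the
number of $D_1$ points is not constant on $\V$. In the second there is an
umbilic with exactly two hyperbolic sectors. Both are impossible, so a) holds.
Conditions c) and d) hold because equivalence preserves them.

\emph{A deformation along a cycle.} Suppose that $\cc$ is a non-hyperbolic
cycle of $\alpha$. Let $k_1$ denote the principal curvature in its direction,
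and $k_2$ the other one, whatever their order. By \cite{GS1},
\begin{equation}\label{e:mult}
\log\pi'(0)=-\oint_\cc\frac{dk_1}{k_2-k_1}.
\end{equation}
As in \cite{GS1}, the curvature $k_2$ will be changed along $\cc$. This must be
done without leaving the class $C^r$.

Near a given $x\in\cc$, the cycle is the regular zero set of a $C^{r-1}$
function $\varphi$. There is a $C^r$ function $\rho$ with the same $2$-jet as
$\varphi^2$ along $\cc$ near $x$. This is clear for $r=\infty$. For finite $r$,
let $T_y$ be the Taylor polynomial of $\varphi$ of degree $r-1$ at $y\in\cc$.
Since $T_y(y)=0$, Leibniz' rule applied to $(T_y-T_{y'})(T_y+T_{y'})$ gives
$$D^i(T_y^2-T_{y'}^2)(y')=o(|y-y'|^{r-i}),\qquad 0\le i\le r,$$
uniformly on a compact arc. So Whitney's Extension Theorem provides $\rho$.

Multiply $\rho$ by a non-negative cut-off function, and consider
$\alpha+t\rho\,N(x)\in\I^r$. It has the same $1$-jet as $\alpha$ along $\cc$.
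So $\cc$ is still a principal cycle, with the same $k_1$ and the same geodesic
curvature $k_g$. The curvature $k_2$ becomes $k_2+t\theta$, where $\theta\ge0$
is supported near $x$ and $\theta(x)>0$.

\emph{Case 1: $k_1$ is not constant on $\cc$.} Orient $\cc$ so that it
attracts, and take $x$ where the derivative of $k_1$ along $\cc$ is not zero.
By \eqref{e:mult}, $\cc$ becomes repelling for small $t$ of a suitable sign.
Each cycle of $\alpha$ has a small transversal arc which $\pi$ or $\pi^{-1}$
sends into its interior. After the deformation each of these arcs still
contains a fixed point, and the arc of $\cc$ contains at least three. So the
number of cycles increases, a contradiction.

\emph{Case 2: $k_1$ is constant on $\cc$.} Then $N+k_1\alpha$ is constant on
$\cc$, so the surface is tangent along $\cc$ to a plane or a sphere. Such a
sphere is not contained in $\alpha(\M)$, for otherwise Baire's Theorem would
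give an open set of umbilics. An inversion centered at a point of the sphere
outside $\alpha(\M)$ turns it into a plane, and preserves lines of curvature
and stability. So assume that $\alpha(\cc)$ lies in the plane $z=0$, with
$N=(0,0,1)$, $k_1=0$ and $k_2\ne0$ along $\cc$.

If $k_g$ is constant, $\alpha(\cc)$ is a circle, and a linear map near the
identity which preserves the plane turns it into a non-circular ellipse. So
$k_g$ may be taken non-constant. The deformation above then gives an element of
$\V$, still called $\alpha$, for which
$$\mu=\oint_\cc k_g\,d(1/k_2)=-\oint_\cc dk_g/k_2\ne0 .$$

Parametrize the nearby leaves by $(\tau,\epsilon)$, where $\epsilon$ is the
initial point on a transversal and $\tau$ is arc length. This parametrization
and its $\tau$-derivative are of class $C^2$. At $\epsilon=0$ put
$\mathbf t=\alpha_\tau$, $\mathbf n=N\wedge\mathbf t$ and
$j=\langle\alpha_\epsilon,\mathbf n\rangle$. There
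$\mathbf n_\tau=-k_g\mathbf t$ and $N_\epsilon=-k_2j\,\mathbf n$.
Differentiating $N_\tau=-k_1\alpha_\tau$ in $\epsilon$ gives
$(k_2j\,\mathbf n)_\tau=k_{1,\epsilon}\,\mathbf t$. So $k_2j$ is constant, and
equal to $1$ after rescaling $\epsilon$, and $k_{1,\epsilon}=-k_g$. Also
$z=z_\epsilon=0$ and $z_{\epsilon\epsilon}=k_2j^2=1/k_2$ at $\epsilon=0$. Hence
the third component of $N$ satisfies
$$(N_3)_\tau=-k_1z_\tau
=\tfrac12\epsilon^3\,k_g\,(1/k_2)_\tau+o(\epsilon^3).$$
Put $\nu(\epsilon)=N_3(0,\epsilon)$ and integrate over one turn:
$$\nu(\pi(\epsilon))-\nu(\epsilon)=\tfrac12\mu\,\epsilon^3+o(\epsilon^3).$$
Since $\nu'(0)=0$ and $\nu''(0)=-1$, the cycle attracts on one side and repels
on the other. This is impossible in $\V$. So b) holds.
\end{proof}

\section{Concluding Remark}

Theorem \ref{t:dense} i) solves Problem 1 of \cite{SG}. Theorem \ref{t:dense}
ii) raises the density class in Theorems 3 and 4 of \cite{GSG} from $2$ to $r$,
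the largest value that makes sense in $\I^r$. Theorem \ref{t:rel} gives the
same kind of approximation for any other class of umbilics of finite type, such
as the codimension two points of \cite{GaS2}. Since $\St^\infty$ is open, its
real analytic elements are also $C^\infty$ dense. Density in an analytic
topology is not addressed here, because twist deformations have small support.

\end{document}
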